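\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Search}{\textsc{Search}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newenvironment{proof}{\trivlist\item[]\emph{Proof}:}%
{\unskip\nobreak\hskip 1em plus 1fil\nobreak$\Box$
\parfillskip=0pt%
\endtrivlist}

\begin{document}

\title{Orthogonal Range Searching and Rectangle Stabbing\\ in Linear Space in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on the word RAM, polylogarithmic query time for orthogonal problems needs only linear space, whatever the (fixed) dimension $d$.
\begin{itemize}
\item {\bf Orthogonal range searching.}
We give a linear-space data structure that answers range counting, emptiness and semigroup queries on $n$ points in $\IR^d$ in $O(\log^{4d-3+\eps}n)$ time, and reports points in polylogarithmic time each. For $d\ge 3$, the previous linear-space bound was $O(n^\eps)$, and the previous structures with polylogarithmic query time spent roughly one logarithmic factor of space for each dimension beyond the second. Our structure can be made fully dynamic. For counting and reporting it can also be made \emph{implicit}, that is, a mere permutation of the input array.

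\item {\bf Rectangle stabbing.}
We give a linear-space data structure with polylogarithmic query time for stabbing $n$ axis-aligned boxes in $\IR^d$. Such a result was known only for $d\le 3$.
\end{itemize}
Queries and preprocessing are deterministic, and preprocessing takes near-linear time. We store only the top of a range tree and recover its leaves by function inversion, building on work of Hellman, of Fiat and Naor, and of Aronov, Cardinal, Dallant, and Iacono. The main technical step is an inversion scheme that can be constructed deterministically in near-linear time and linear space.
\end{abstract}

\section{Introduction}

This paper concerns the space needed for the two basic query problems about axis-aligned boxes: (a) \emph{orthogonal range searching}, where the input consists of points and the query is a box, and (b) \emph{rectangle stabbing}, where the roles are exchanged. Throughout, the dimension $d\ge 2$ is a constant, $\eps>0$ is an arbitrarily small constant, and $k$ is the number of objects reported. Space is measured in words. The models are described in Appendix~\ref{app:models}.

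\subsection{Orthogonal range searching}

We are to preprocess $n$ points in $\IR^d$ so that the points in a query box can be counted or reported. More generally, the points may carry weights from a commutative semigroup, and we want the total weight in the box. We call this a \emph{sum query}. Counting, emptiness and maximum queries are special cases.

The range tree~\cite{b80} has polylogarithmic query time and takes $O(n\log^{d-1}n)$ space. In the plane, Chazelle~\cite{c88} compressed it to linear space. In higher dimensions, compression has saved only about one logarithmic factor. The known bounds are $O(n(\log n/\log\log n)^{d-2})$ space for counting~\cite{jms04} and $O(n\log^{d-2+\eps}n)$ space for fast reporting~\cite{abr00,clp11}. With linear space and $d\ge 3$, the best query time we are aware of is the $O(n^\eps)$ bound of Bentley and Maurer~\cite{bm80} from 1980. This leaves a basic question:
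\begin{center}
\emph{Beyond the plane, can linear space be combined with polylogarithmic query time?}
\end{center}
There was some reason to expect a negative answer. On a pointer machine, reporting in $\log^{O(1)}n+O(k)$ time requires $\Omega(n(\log n/\log\log n)^{d-1})$ space~\cite{c90a}. We show that the answer is positive.

\begin{itemize}
\item We obtain a linear-space structure that answers sum queries in $O(\log^{4d-3+\eps}n)$ time and reporting queries in $O(\log^{4d-3+\eps}n+k\log^{2d-1+\eps}n)$ time (Theorem~\ref{thm:main}). Besides the input array, which may be in any order, it uses only $o(n)$ words.
\end{itemize}

For general semigroups the exponent has the right order of growth: with $O(n)$ stored sums, some query needs $\Omega(\log^{d-1}n)$ semigroup operations~\cite{c90b}.

\subparagraph*{Implicit and dynamic structures.}
An \emph{implicit} structure consists of the input array, suitably permuted, and nothing else. The textbook example for range searching is the $k$-d tree~\cite{b75}, with query time $O(n^{1-1/d})$.

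\begin{itemize}
\item We obtain an implicit structure for range counting and reporting with polylogarithmic query time (Theorem~\ref{thm:implicit}). We also obtain a linear-space structure that supports sum queries, insertions and deletions in polylogarithmic time, amortized for updates (Theorem~\ref{thm:dynamic}).
\end{itemize}

\subparagraph*{Range restrictions for other problems.}
Range trees are also the standard way to add range restrictions to another data structure, at the price of a logarithmic factor in space for each restriction~\cite{wl85}. This price can be avoided in nonorthogonal problems too.

\begin{itemize}
\item For $n$ sites in the plane, each with $d$ numerical attributes, we obtain a linear-space structure that finds, in polylogarithmic time, the exact nearest site among those whose attributes lie in a query box (Theorem~\ref{thm:nn}).
\end{itemize}

\subsection{Rectangle stabbing}

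Here we are to preprocess $n$ possibly overlapping boxes in $\IR^d$ so that the boxes containing a query point can be found. Afshani, Arge, and Larsen~\cite{aal12} gave structures for all dimensions with polylogarithmic query time and superlinear space. In 3-d, Rahul~\cite{r15} reached $O(n\log^*n)$ space on a pointer machine. Chan, Nekrich, Rahul, and Tsakalidis~\cite{cnrt18} then reached linear space on the $w$-bit word RAM, with query time $O(\log_w^2n+k)$, and pointed to the superlinear space of known structures as an obstacle in higher dimensions. The obstacle is tied to the question above, because stabbing in $\IR^{2d}$ contains range searching in $\IR^d$.

\begin{itemize}
\item For every $d$ we obtain a linear-space structure that answers stabbing sum queries, including counting and stabbing-max, in $O(\log^{5d-3+\eps}n)$ time. It reports the stabbed boxes in $O(\log^{2d-1+\eps}n)$ additional time each (Theorem~\ref{thm:stab}).
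\end{itemize}

\subsection{Our techniques}

\subparagraph*{Leaves are preimages.}
Cut off a range tree at the nodes with about $\tau$ points, and call these nodes \emph{buckets}. If $\tau$ is slightly larger than $\log^{d-1}n$, the remaining tree has $o(n)$ nodes. All the superlinear space is then spent on saying which points are in which bucket. The buckets form $O(\log^{d-1}n)$ partitions of the same $n$ points. In each partition, the bucket of a given point is easy to \emph{compute}, by walking down the stored tree. So the list of points in a bucket is a preimage under a function that we can evaluate quickly. Function inversion lets us list a preimage in about $\tau^3$ evaluations, using about $n/\tau$ stored words in place of $n$. Since $\tau$ is polylogarithmic, so is the slowdown.

\subparagraph*{Deterministic inversion.}
Inversion schemes follow chains that alternate between the function and a \emph{link} that maps values back to arguments. Only the two ends of each chain are stored. The links are normally random hash functions. In our range of parameters we can afford links whose descriptions have nearly linear size. We assemble them from small pieces, each chosen greedily from a family of polylogarithmic size. One inequality, (\ref{eq:good}) below, then bounds both the query time and the space.

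\subparagraph*{Related work.}
Inversion by chains is due to Hellman~\cite{h80}. Fiat and Naor~\cite{fn99} made it rigorous for arbitrary functions, and our cubic trade-off has the same form as theirs. Changing the link at every step is Oechslin's idea~\cite{o03}.

The connection between inversion and range searching is due to Aronov, Cardinal, Dallant, and Iacono~\cite{acdi24}, which is the closest earlier work. For $N$ integer points given as the image of a function, and $0<\alpha<1$, they obtain $\widetilde O(N^{1-\alpha/3})$ space and $\widetilde O(N^\alpha)$ query time. Their bounds address polynomial query times and suppress the polylogarithmic factors at issue here. To our knowledge the consequence for linear space has not been stated before, although a version of Theorem~\ref{thm:main} with randomized preprocessing and a larger exponent can be reached by rerunning their argument with polylogarithmic parameters. Inversion has been used to remove space overheads from explicit data structures by McCauley~\cite{m24}, for approximate nearest neighbors, and by Bibbens, Borevitz, and McCauley~\cite{bbm26}, for text indexing with mismatches. Our proofs do not depend on any of these results.

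\section{Listing Buckets without Storing Them}\label{sec:inv}

\subparagraph{Preliminaries.}
Write $[n]=\{0,\ldots,n-1\}$. Let $\tau$ be an integer with $4\le\tau\le n^{1/6}$. Let $g:[n]\to[m]$ map \emph{elements} to \emph{keys}, where $m=O(n/\tau)$, and suppose that every \emph{bucket} $g^{-1}(y)$ has at most $\tau$ elements. In particular $m\ge n/\tau$. We want to list a given bucket, with the ability to evaluate $g$ but with far fewer than $n$ stored words.

Fix a prime $P$ with $\tau^4\le P\le 2\tau^4$. Cut the elements into \emph{pages} of $P$ consecutive integers, and let $X$ be the union of the complete pages. Fewer than $P\le n/\tau$ elements lie outside $X$. Cut the keys into \emph{segments} of $\tau^2$ consecutive integers; the last may be shorter.

A \emph{link} is a map $\phi:[m]\to X$ described by one triple $(\pi,a,b)$ per segment, where $\pi$ is a complete page, $1\le a<P$ and $0\le b<P$. It sends a key $y$ of that segment to the element in position
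\[
\bigl(a\cdot(y\bmod\tau^2)+b\bigr)\bmod P
\]
of the page $\pi$. A link takes $O(m/\tau^2+1)=O(n/\tau^3)$ words and is evaluated in constant time. It is injective on each segment. If $a$ and $b$ are uniformly random, then each key of the segment goes to a uniformly random element of $\pi$, and two distinct keys go to a uniformly random pair of distinct elements of $\pi$.

\subparagraph{Data structure.}
We store links $\phi_1,\ldots,\phi_K$. A \emph{state} is a pair $(j,y)$ with $0\le j\le K$ and $y\in[m]$. A \emph{chain} is specified by a start state $(j,y_j)$ and a length $t$, with $1\le t\le\tau$ and $j+t\le K$. It generates
\[
x_i=\phi_i(y_{i-1}),\qquad y_i=g(x_i)\qquad (i=j+1,\ldots,j+t).
\]
For these values of $i$, we say that the chain \emph{covers} the element $x_i$ and \emph{reaches} the state $(i,y_i)$. It \emph{ends} at $(j+t,y_{j+t})$. Besides the links, we store:
\begin{enumerate}
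\item \emph{A set of chains.} Of each chain we keep only the start and the end, in an array sorted by end.
\item \emph{An explicit list} of pairs $(g(x),x)$, sorted by key.
\end{enumerate}
The construction will guarantee two properties.
\begin{itemize}
\item[(I1)] No state is reached by two chains.
\item[(I2)] Every element is covered by a chain or appears in the explicit list.
\end{itemize}

\subparagraph{Query algorithm.}
To list the bucket of $y$, first take the elements with key $y$ from the explicit list. Then do the following for each $j=1,\ldots,K$.
\begin{enumerate}
\item Starting at $(j,y)$, move repeatedly from a state $(i,y')$ to $(i+1,g(\phi_{i+1}(y')))$. Stop at the first state, possibly $(j,y)$ itself, that is the end of a stored chain. Give up after examining $\tau$ states, or after examining a state with $i=K$.
\item If an end was found, regenerate that chain from its start and collect the elements $x$ on it with $g(x)=y$.
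\end{enumerate}
Finally remove duplicates by sorting.

Only elements of the bucket are collected. Conversely, suppose that $g(x)=y$ and that $x=x_j$ on some chain. That chain reaches $(j,y)$, so the walk from $(j,y)$ follows it and arrives at its end within $\tau$ states. By (I1), no state on the way is the end of another chain. Hence this chain is regenerated and $x$ is collected. By (I2) the whole bucket is listed. The query makes $O(K\tau)$ evaluations of $g$ and spends $O(K\tau\log n)$ further time.

\subparagraph{Construction.}
Let $s=\lfloor n/\tau^2\rfloor$. We put the elements outside $X$ in the explicit list. We maintain the set $R$ of elements not yet dealt with, initially $X$, and a set of \emph{live} chains whose current keys are distinct. As long as $|R|>n/\tau$, we run another round. Round $j$ defines $\phi_j$, as follows.

\begin{enumerate}
\item Start new chains at states $(j-1,y)$, using keys $y$ that are not the current key of a live chain, until there are exactly $s$ live chains. The keys in $[s]$ suffice for this.

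\item Go through the segments one at a time. For each segment choose a triple as in Lemma~\ref{lem:choice} below, or arbitrarily if the segment holds no current key. Each live chain whose current key $y$ lies in the segment \emph{proposes} the element $\phi_j(y)$. A proposal $x$ \emph{clashes} if $g(x)$ is also the key of another proposal of this round, made in this segment or in an earlier one. Remove all proposed elements from $R$.

\item Extend each chain whose proposal does not clash. If a proposal clashes, add it to the explicit list and end its chain at the previous state. Also end every chain that now has length $\tau$.
\end{enumerate}

When $|R|\le n/\tau$, we add $R$ to the explicit list and end all live chains. Chains of length zero are discarded. In each round the proposals that do not clash have distinct keys. This gives (I1) and keeps the current keys distinct. An element leaves $R$ only when it is covered or listed, which gives (I2).

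It remains to choose the triples. Let $r>n/\tau$ be the size of $R$ at the start of the round, and put
\[
\mu=\frac{6n}{\tau r}.
\]
For a candidate triple, let $\gamma$ be the number of the segment's proposals that lie in the current set $R$, and let $\kappa$ be the number that clash. Let $D$ be the set of elements of $X$ whose key is the key of a proposal from an earlier segment of this round.

\begin{lemma}\label{lem:choice}
Suppose that the segment holds $u\ge1$ current keys. If the complete page $\pi$ maximizes $\mu|R\cap\pi|-|D\cap\pi|$, then some triple $(\pi,a,b)$ satisfies
\begin{equation}\label{eq:good}
\kappa+\frac u\tau\ \le\ \mu\gamma .
\end{equation}
\end{lemma}

\begin{proof}
A round makes $s\le r/2$ proposals. So throughout the round $|R|\ge r/2$ and $|D|\le s\tau\le n/\tau$. Hence $\mu|R|-|D|\ge 2n/\tau$. There are at most $n/P$ complete pages, so the best one has
\[
\frac{\mu|R\cap\pi|-|D\cap\pi|}{P}\ \ge\ \frac2\tau .
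\]
Choose $a$ and $b$ uniformly at random. Then $\mathbb E\gamma=u|R\cap\pi|/P$. A proposal clashes only if it lies in $D$ or shares its key with one of the other $u-1$ proposals of the segment. Two given proposals share a key with probability at most $(\tau-1)/(P-1)$. Since $u\le\tau^2$ and $P\ge\tau^4$,
\[
\mathbb E\kappa\ \le\ u\,\frac{|D\cap\pi|}{P}+u\,\frac{(\tau^2-1)(\tau-1)}{\tau^4-1}
\ \le\ u\,\frac{|D\cap\pi|}{P}+\frac u\tau .
\]
Therefore $\mathbb E[\mu\gamma-\kappa]\ge u/\tau$, and some pair $(a,b)$ attains this value.
\end{proof}

\subparagraph{Space and query time analysis.}
Let $r_{j-1}$ and $r_j$ be the sizes of $R$ before and after round $j$, and let $\kappa_j$ be the number of clashes in that round. Summing (\ref{eq:good}) over the segments gives
\[
\kappa_j+\frac s\tau\ \le\ \frac{6n}{\tau}\cdot\frac{r_{j-1}-r_j}{r_{j-1}}\ \le\ \frac{6n}{\tau}\ln\frac{r_{j-1}}{r_j}.
\]
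We have $r_0\le n$, and $r_j\ge r_{j-1}/2>n/(2\tau)$ for every round $j$ that is run. The sum over the rounds telescopes:
\begin{equation}\label{eq:total}
\sum_{j=1}^K\kappa_j+\frac{Ks}{\tau}\ \le\ \frac{6n}{\tau}\ln(2\tau).
\end{equation}
In particular the construction stops, and $K=O(\tau^2\log\tau)$.

A chain ends because of a clash, or after $\tau$ of the $Ks$ proposals, or after the last round. So by (\ref{eq:total}) there are at most $\sum_j\kappa_j+Ks/\tau+s=O((n/\tau)\log\tau)$ chains. The explicit list has at most $\sum_j\kappa_j+2n/\tau$ entries, and the links take $O(Kn/\tau^3)$ words. All three parts thus take $O((n/\tau)\log\tau)$ words.

\subparagraph{Preprocessing time analysis.}
During the construction we keep a table of $g$ and of its buckets, in $O(n)$ words. We keep the counts $|R\cap\pi|$ and $|D\cap\pi|$ for every page, and a heap of the pages ordered as in Lemma~\ref{lem:choice}. The heap is rebuilt at the start of each round, in $O(n/P)$ time. A proposal changes at most $\tau+1$ counts, at a cost of $O(\tau\log n)$. For a segment with $u$ current keys we try all pairs $(a,b)$, in $O(P^2u\log\tau)$ time. There are $Ks=O(n\log\tau)$ proposals in all, so the total time is $O(n\tau^9\log n)$. We have proved the following.

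\begin{lemma}\label{lem:inv}
Let $4\le\tau\le n^{1/6}$, and let $g:[n]\to[m]$ have $m=O(n/\tau)$ and buckets of size at most $\tau$. There is an index of $O((n/\tau)\log\tau)$ words, of $O(\log n)$ bits each, with which any bucket can be listed using $O(\tau^3\log\tau)$ evaluations of $g$ and $O(\tau^3\log\tau\log n)$ further time. It can be built deterministically with $n$ evaluations of $g$, $O(n\tau^9\log n)$ further time and $O(n)$ words of working space.
\end{lemma}

\section{Orthogonal Range Searching}\label{sec:range}

\subparagraph{Preliminaries.}
The points $p_0,\ldots,p_{n-1}$ and their weights are given in a read-only array. We identify a point with its position in the array, and use positions to break ties when points are ordered along an axis. Fix $\tau$ with $4\le\tau\le n^{1/6}$, and let $h=\lceil\log_2(n/\tau)\rceil$.

\subparagraph{Data structure.}
We build a tree of depth $h$. Each node $v$ has an associated set of points $S_v$, which is \emph{not} stored. The root has all the points. To \emph{split $v$ along axis $j$} is to give it two children, holding the first $\lfloor|S_v|/2\rfloor$ and the last $\lceil|S_v|/2\rceil$ points of $S_v$ in the order of the $j$-th coordinate. The root is split along each of the $d$ axes. A node of depth less than $h$ that came from a split along axis $j$ is split along each of the axes $j,\ldots,d$.

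A node of depth $i$ has $\lfloor n/2^i\rfloor$ or $\lceil n/2^i\rceil$ points. So the leaves, which we call buckets, have between $\lfloor\tau/2\rfloor$ and $\tau$ points. The \emph{signature} of a node is the nondecreasing sequence of axes on its path from the root. There are $\binom{i+d-1}{d-1}$ signatures of length $i$. The nodes with a given signature of length $i$ partition the $n$ points. They are named by the $2^i$ binary strings that record which half was taken at each split.

We store two things.
\begin{enumerate}
\item \emph{The tree.} A node $v$ stores its child pointers, its signature and name, the size and total weight of $S_v$, and the positions of the first and last point of $S_v$ along each axis. This is $O(1)$ words, since a signature is determined by $d$ counts.

\item \emph{The inversion indexes.} For each signature $\sigma$ of length $h$, let $g_\sigma:[n]\to[2^h]$ map a point to the name of the bucket with signature $\sigma$ that contains it. We store the index of Lemma~\ref{lem:inv} for $g_\sigma$. The lemma applies because $2^h<2n/\tau$.
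\end{enumerate}

To evaluate $g_\sigma(x)$, walk down from the root along the axes in $\sigma$. At each step compare $p_x$ with the last point of the first child along the current axis. This takes $O(\log n)$ time and uses only the tree and the input array. Hence we can list the points of any bucket in time
\[
T=O(\tau^3\log\tau\log n).
\]

\subparagraph{Query algorithm.}
Let the query box be $I_1\times\cdots\times I_d$. We call $\Search(\mathit{root},1)$, where $\Search(v,j)$ applies the first of the following rules that fits.
\begin{enumerate}
\item If $v$ is a bucket, list $S_v$ and return the total weight of those of its points that lie in the box.
\item If $j=d+1$, return the stored weight of $S_v$.
\item If the interval spanned by the $j$-th coordinates of $S_v$ is disjoint from $I_j$, return the empty sum. If it is contained in $I_j$, return $\Search(v,j+1)$.
\item Otherwise return the sum of $\Search(v',j)$ over the two children $v'$ of $v$ along axis $j$.
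\end{enumerate}
In every call $\Search(v,j)$, all points of $S_v$ satisfy the constraints $I_1,\ldots,I_{j-1}$, and the signature of $v$ contains no axis greater than $j$. So the children in rule~4 exist, and each point in the box contributes exactly once.

To report the points, we replace rule~2. We descend from $v$ along axis $d$ to all the buckets below it, and list each of them.

\subparagraph{Query time analysis.}
A \emph{run} consists of one call that is either the initial call or made by rule~3, together with the calls that descend from it through rule~4 alone. All calls of a run have the same $j$. At any one depth, their nodes hold disjoint stretches of the order along axis $j$. Rule~4 applies only to a node whose stretch straddles an end of $I_j$, so it applies to at most two of them. A run therefore has at most four calls at each depth.

Each call starts at most one run for axis $j+1$. Hence there are $O(h^{d-1})$ runs with $j\le d$, and $O(h^d)$ calls in total. Rule~1 is applied at most four times in each run with $j\le d$, and never with $j=d+1$. So a sum query takes $O(h^d+h^{d-1}T)=O(\tau^3\log\tau\log^dn)$ time. In a reporting query, each additional bucket contributes at least $\lfloor\tau/2\rfloor$ points to the output. The additional time is thus $O(T/\tau)$ per point.

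\subparagraph{Space and preprocessing analysis.}
The tree has
\[
\sum_{i\le h}2^i\binom{i+d-1}{d-1}=O\left(\frac n\tau\log^{d-1}n\right)
\]
nodes. There are $O(\log^{d-1}n)$ inversion indexes, each of $O((n/\tau)\log\tau)$ words.

We build the tree depth first, by linear-time median selection, in $O(n\log^dn)$ time. Only the sets on the current path are kept, and their sizes decrease geometrically. We then build the indexes one after another. This yields the following trade-off.

\begin{lemma}\label{lem:tradeoff}
For $4\le\tau\le n^{1/6}$ there is a structure of $O((n/\tau)\log\tau\log^{d-1}n)$ words which, with read-only access to the points, answers sum queries in $O(\tau^3\log\tau\log^dn)$ time. It reports the points in a box in $O(\tau^2\log\tau\log n)$ additional time each. It can be built deterministically in $O(n\tau^9\log^dn)$ time with $O(n)$ additional words of working space.
\end{lemma}

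Now take $\tau=\lceil\log^{d-1+\eps/4}n\rceil$. The condition on $\tau$ holds once $n$ exceeds a constant, and smaller inputs are simply scanned. The structure then has $O(n\log\log n/\log^{\eps/4}n)$ words.

\begin{theorem}\label{thm:main}
For $n$ weighted points in $\IR^d$ there is a data structure, consisting of the input array and $o(n)$ further words, that answers orthogonal range sum queries in $O(\log^{4d-3+\eps}n)$ time and reporting queries in $O(\log^{4d-3+\eps}n+k\log^{2d-1+\eps}n)$ time. It can be built deterministically in $n\log^{O(d)}n$ time and $O(n)$ space.
\end{theorem}

The implicit and dynamic versions are given in Appendix~\ref{app:variants}, and the application to nearest neighbors in Appendix~\ref{app:nn}.

\section{Rectangle Stabbing}\label{sec:stab}

Stabbing in $\IR^d$ is a range query on points in $\IR^{2d}$, so Theorem~\ref{thm:main} already gives linear space and polylogarithmic time. Interval trees~\cite{e83} give a smaller exponent.

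\subparagraph{Data structure.}
Let $c_1$ be a median of the endpoints of the boxes along axis~1. Recurse on the boxes entirely to the left of $c_1$, and on those entirely to the right. Pass the remaining boxes, whose first interval contains $c_1$, to the same construction for axis~2, and so on. After axis $d$ we are left with \emph{groups}. Every box is in exactly one group, and the boxes of a group all contain a common point $c=(c_1,\ldots,c_d)$. For each group and each of the $2^d$ corners of a box, we build the structure of Theorem~\ref{thm:main} on the set of those corners.

\subparagraph{Query algorithm and analysis.}
Given $q$, we follow one path of length $O(\log n)$ in each interval tree that we enter, and enter the next-level structure of each node on the path. This identifies $O(\log^dn)$ groups, which include all boxes that contain $q$.

Consider a box in a group with common point $c$. If $q_j\le c_j$, its $j$-th interval contains $q_j$ exactly when the lower endpoint is at most $q_j$. If $q_j>c_j$, the same holds exactly when the upper endpoint is at least $q_j$. So the group is handled by one $d$-dimensional range query on one of its corner sets.

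Every node of every interval tree passes on at least one box, so the trees have $O(n)$ nodes in total. The groups are disjoint, so their structures take $O(n)$ space in total.

\begin{theorem}\label{thm:stab}
For $n$ weighted axis-aligned boxes in $\IR^d$ there is a data structure of $O(n)$ words that computes the total weight of the boxes containing a query point in $O(\log^{5d-3+\eps}n)$ time, and reports these boxes in $O(\log^{5d-3+\eps}n+k\log^{2d-1+\eps}n)$ time. It can be built deterministically in $n\log^{O(d)}n$ time.
\end{theorem}

\appendix
\section*{Appendix}

\section{On the Models}\label{app:models}

We use a word RAM with words of $\Omega(\log n)$ bits and the usual arithmetic operations. A coordinate occupies one word and is only ever compared with other coordinates, so coordinates may equally be real numbers. A weight occupies one word, a semigroup operation takes constant time, and an identity is adjoined to represent the empty sum. Appendix~\ref{app:nn} additionally uses constant-time arithmetic on real coordinates.

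On an arithmetic pointer machine~\cite{c88}, an array can be replaced by a balanced tree. Our structures therefore keep their linear space in that model, and their query times grow by a factor $O(\log n)$. This is consistent with the lower bound of~\cite{c90a}, which allows only constant time per reported point.

\section{Implicit and Dynamic Versions}\label{app:variants}

\begin{theorem}\label{thm:implicit}
Any $n$ distinct points in $\IR^d$ can be arranged in an array of length $n$ so that, with nothing else stored, orthogonal range counting takes $\log^{O(d)}n$ time and reporting takes $(k+1)\log^{O(d)}n$ time. A query uses $\log^{O(d)}n$ words of scratch space.
\end{theorem}

\begin{proof}
Sort the points lexicographically and apply Lemma~\ref{lem:tradeoff} with $\tau=\lceil\log^{d+1}n\rceil$ and unit weights. The structure contains no coordinates, only integers of $O(\log n)$ bits. Its total length is $O(n\log\log n/\log n)$ bits, which is at most $\lfloor n/2\rfloor$ for large $n$.

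We encode it by the standard method of swapping pairs~\cite{m86}: exchange entries $2i$ and $2i+1$ of the array exactly when bit $i$ of the structure is~1. One lexicographic comparison of these two entries reveals the bit, and also tells us which of them is $p_{2i}$ and which is $p_{2i+1}$. So the query algorithm can be simulated with a slowdown of $O(\log n)$.
\end{proof}

\begin{theorem}\label{thm:dynamic}
A set of $n$ weighted points in $\IR^d$ can be maintained in $O(n)$ space, with insertions and deletions in $\log^{O(d)}n$ amortized time, sum queries in $\log^{O(d)}n$ time, and reporting queries in $(k+1)\log^{O(d)}n$ time.
\end{theorem}

\begin{proof}
For insertions we use the logarithmic method~\cite{bs80}. The points are divided among $O(\log n)$ static structures, and each point takes part in $O(\log n)$ rebuildings in the amortized sense. By Theorem~\ref{thm:main}, a rebuilding takes near-linear time and linear space.

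To delete a point, we find it by a reporting query and mark it. The sets $S_v$ and the functions $g_\sigma$ do not change. The point lies in one node of each signature, and these $O(\log^dn)$ nodes are found by walking down the tree. We recompute, from the bottom up, the number and total weight of the unmarked points in each of them. For a bucket we do so by listing it, and for any other node by combining its two children along axis $d$.

Queries ignore marked points and skip nodes without unmarked points. So every additional bucket listed by a reporting query yields some output. When half of all stored points are marked, we rebuild everything.
\end{proof}

\section{Nearest Neighbors with Range Restrictions}\label{app:nn}

The input consists of $n$ records, each with a \emph{site} in the plane and an attribute point in $\IR^d$. We assume that no three sites are collinear and no four are cocircular. A query gives a point $q$ in the plane and a box in $\IR^d$. It asks for a site nearest to $q$ among the records whose attribute point lies in the box.

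We first reduce nearest neighbor search to listing one small group of sites. Separators were used in a similar way by Chan and Chen~\cite{cc08}.

\begin{lemma}\label{lem:router}
For a set $S$ of $N\ge\tau$ sites, there are a subset $Z$, a partition of $S\setminus Z$ into $O(N/\tau)$ groups of at most $\tau$ sites, and a structure of $O(N/\sqrt\tau)$ words with the following property. Given $q$, it returns in $O(\log N)$ time a site $z\in Z$ nearest to $q$ in $Z$, and the name of at most one group. If $z$ is not a nearest site of $S$, then this group contains one.
\end{lemma}

\begin{proof}
Every planar graph on $N$ vertices has $O(N/\sqrt\tau)$ vertices whose removal leaves components of at most $\tau$ vertices~\cite{lt80}. Let $Z$ be a nonempty set of this kind in the Delaunay graph of $S$. Merge the components greedily into $O(N/\tau)$ groups of size at most $\tau$. Store a point location structure~\cite{k83} for the Voronoi diagram of $Z$.

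For $z\in Z$, label each ray from $z$ as follows. If the ray leaves the cell of $z$ in the Voronoi diagram of $S$, take a site that is nearest to the points just beyond the exit. If this site is not in $Z$, the label is its group. In all other cases the label is empty.

Consecutive Voronoi neighbors of $z$ are adjacent in the Delaunay graph. So if both are outside $Z$, they are in the same group. As the ray turns, the label can therefore change only at an edge shared with a site of $Z$, or at the unbounded part of the cell. By planarity there are $O(|Z|)$ such edges in total. For each $z$ we store the maximal angular intervals with a constant label, some of which may be single directions. This takes $O(|Z|)$ words in total. A query finds $z$ and returns the label of the ray from $z$ through $q$, found by binary search. If $q=z$ it returns no group.

Suppose that $z$ is not a nearest site of $S$ to $q$. Let $e$ be the last point of the segment $zq$ in the cell of $z$ in the diagram of $S$. By convexity, $z$ is a nearest site of $Z$ all along $zq$. Beyond $e$ some site is strictly closer than $z$, so every nearest site there is outside $Z$. The closed Voronoi cells that meet the half-open segment $(e,q]$ cover a connected set, and cells that touch belong to adjacent sites. So all their sites are in one component. This component contains both the site that defines the label and the sites nearest to $q$.
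\end{proof}

\begin{theorem}\label{thm:nn}
There is a data structure of $O(n)$ words that answers exact planar nearest neighbor queries, restricted to the records with attributes in a query box of $\IR^d$, in $\log^{O(d)}n$ time.
\end{theorem}

\begin{proof}
Build the structure of Section~\ref{sec:range} on the attribute points, with $\tau=\lceil\log^{2d+1}n\rceil$. Every node $v$ of depth less than $h$ has at least $\tau$ records. At each such node, store the structure of Lemma~\ref{lem:router} for the sites of $S_v$, but not the contents of its groups.

Fix a signature $\sigma$ of length less than $h$. Number the $O(n/\tau)$ groups of all nodes with signature $\sigma$ consecutively. Define a function $g'_\sigma$ on the records as follows. Given record $x$, walk down to the node $v$ with signature $\sigma$ that contains it, and query the structure of $v$ with the site of $x$ itself. If the site returned is that of $x$, give $x$ the dummy key $\lfloor x/\tau\rfloor$, taken from a separate range of keys. Otherwise give it the number of the group returned. A site is its own unique nearest site, so in the second case this is the group containing $x$.

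Thus $g'_\sigma$ has $O(n/\tau)$ keys and buckets of size at most $\tau$, and can be evaluated in $O(\log n)$ time. We store the index of Lemma~\ref{lem:inv} for it. Each of the $O(\log^dn)$ signatures costs $O(n/\sqrt\tau)$ words, for a total of $o(n)$.

To answer a query we run $\Search$, keeping the site nearest to $q$ in place of a sum. In rule~2 we query the structure of Lemma~\ref{lem:router} at $v$, list the group it returns, and take the nearest among that group and $z$. In all we list $O(\log^dn)$ groups and buckets, each in $O(\tau^3\log\tau\log n)$ time.
\end{proof}

\section{Final Remarks}

\subparagraph*{The cost per output.}
Our reporting bounds charge polylogarithmic time for each object reported. Linear space with query time $\log^{O(1)}n+O(k)$ remains open, even for range reporting in the plane.

\subparagraph*{The exponent.}
For semigroup range queries with linear space, the best exponent of $\log n$ lies between $d-1$ and $4d-3+\eps$. Most of the gap comes from the factor $\tau^3$ in Lemma~\ref{lem:inv}.

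\subparagraph*{Stabbing in 3-d.}
Our results concern space. For $d=3$ the linear-space structure of~\cite{cnrt18} is faster than ours, and we do not settle the conjecture made there that its $O(\log_w^2n+k)$ query time is optimal.

\end{document}
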